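\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\title{Existence and sharp asymptotics near criticality for multi-bump self-similar solutions of the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study radial finite-energy self-similar solutions of $i\psi_t+\Delta\psi+|\psi|^{p-1}\psi=0$ in $\R^d$ for $p$ slightly above $1+\frac4d$. For all $d,k\geq1$ we construct a profile with exactly $k$ bumps, which are humps if $d=1$ and rings if $d\geq2$. Conversely, we describe all sequences of profiles with boundedly many bumps as $p\downarrow1+\frac4d$, apart from those whose central value tends to $1$. We obtain the positions of the bumps and the nonlinear eigenvalue with explicit constants. A central peak can be surrounded by rings if $d=2$, but not if $d\geq3$. The proofs combine an induction over the bumps, a pointwise Pohozaev identity, and a mass flux balance.
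\end{abstract}

\section{Introduction}

Let $d\geq1$ and $p>1$ be such that $s:=\frac d2-\frac2{p-1}$ is positive and small, and consider
\begin{equation}\label{nls}
i\psi_t+\Delta\psi+|\psi|^{p-1}\psi=0\quad\text{in }\R^d.
\end{equation}
For $b>0$, the function $(-2bt)^{-\frac1{p-1}-\frac i{2b}}\Psi(x/\sqrt{-2bt})$ solves \eqref{nls} for $t<0$ if and only if
\begin{equation}\label{prof}
\Delta\Psi-\Psi+ib\Big(\frac2{p-1}\Psi+x\cdot\nabla\Psi\Big)+|\Psi|^{p-1}\Psi=0\quad\text{in }\R^d.
\end{equation}
A \emph{profile} is a pair $(b,\Psi)$, where $\Psi\not\equiv0$ is a radial (even, if $d=1$) classical solution of \eqref{prof} with $\nabla\Psi\in L^2$ and $\Psi\in L^{p+1}$. We fix the phase by $\Psi(0)>0$. Our subject is the set of profiles as $s\to0$.

Profiles with a \emph{single peak} are well understood. Formal arguments (see \cite{SS}) predict a branch issuing from the ground state along which $s\sim Cb^{-1}e^{-\pi/b}$. Kopell and Landman \cite{KL} treated the cubic radial ODE with a noninteger $d$ close to $2$, and Bahri, Martel and Rapha\"el \cite{BMR} constructed this branch for \eqref{prof} in every dimension. Stable blow-up at the self-similar rate was obtained in \cite{MRS}. For profiles away from the critical exponent we refer to \cite{DS,DF,DL}.

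Much less has been proved about \emph{multi-bump} profiles. Budd, Chen and Russell \cite{BCR} found numerically a countable family, labelled near criticality by the number of maxima of $|\Psi|$, and Budd \cite{B} derived formal asymptotics; see also \cite{PS,YRZ}. Rottsch\"afer and Kaper \cite{RK} gave a geometric construction of multi-bump solutions, again for the cubic ODE with a noninteger $d$ close to $2$. In integer dimensions, Dahne and Figueras \cite{DF} proved with computer assistance that there are profiles with $j$ intervals of monotonicity for $j\leq8$ if $(d,p)=(1,5.6)$, and for $j\leq2$ if $(d,p)=(3,3)$. On the line, Chapman et al.\ \cite{C1} predicted by matched asymptotics and numerics that a branch with any number of humps emerges at $p=5$, together with laws for the positions and for $b$. Planar configurations are computed in \cite{C2}. To our knowledge, the existence of profiles with an arbitrary prescribed number of bumps was open in every integer dimension.

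In this paper we prove their existence in all dimensions and determine their asymptotic behavior. Some notation is needed first. A \emph{maximum} of a profile is a local maximum point of $r\mapsto|\Psi(r)|$, taken on $[0,\infty)$ if $d\geq2$ and on $\R$ if $d=1$. A \emph{bound state} is a real radial solution of
\begin{equation}\label{bs}
\Delta u-u+|u|^{4/d}u=0\quad\text{in }\R^d
\end{equation}
with $u(0)>0$ that vanishes at infinity. The positive one is denoted by $Q$. Let
\[
q(t):=\Big(\frac{d+2}d\Big)^{d/4}\operatorname{sech}^{d/2}\Big(\frac{2t}d\Big)
\]
be the soliton of $\ddot q-q+q^{1+4/d}=0$, and set
\[
\kappa:=\sqrt{\frac{2(d-1)}d},\qquad\lambda:=\sqrt{\frac{d+1}{2d}},\qquad
\theta:=\pi-\arccos\frac1d-\sqrt{1-\frac1{d^2}},\qquad\gamma:=\frac{4\,\Gamma(d)}{d\,\Gamma(\frac d2)^2}.
\]
Finally, let $(\nu,\chi):=(\frac12,2)$ if $d=1$, and $(\nu,\chi):=(\lambda^{-6},1)$ if $d\geq2$.

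\begin{theo}[Existence]\label{T1}
Let $d\geq1$ and $k\geq1$.
\begin{enumerate}
\item[(i)] For every sufficiently small $s>0$ there is a profile with exactly $k$ maxima. As $s\to0$, $\Psi(0)\to Q(0)$ if $d=1$ and $k$ is odd, and $\Psi(0)\to0$ otherwise.
\item[(ii)] Let $d=2$ and $n\geq0$. There is a bound state $u$ with $n$ zeros such that, for every sufficiently small $s>0$, there are two distinct profiles with exactly $n+1+k$ maxima, both converging to $u$ locally uniformly as $s\to0$.
\end{enumerate}
\end{theo}

\begin{theo}[Asymptotic classification]\label{T2}
Consider any sequence of profiles with $s\to0$ and a bounded number of maxima. Then $b\to0$ and $\Psi(0)$ is bounded. Suppose that $\Psi(0)\to\mu\neq1$. Then $\Psi\to u$ locally uniformly, where $u$ is zero or a bound state.

Pass to a subsequence, and let $r_1<\dots<r_k$ be all the maxima if $d=1$, and the maxima that tend to infinity if $d\geq2$. If $u=0$, then $k\geq1$. Uniformly in $r$,
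\begin{equation}\label{shape}
|\Psi(r)|=|u(r)|+\sum_{j=1}^k\lambda^{d/2}q(\lambda(r-r_j))+o(1),
\end{equation}
where $|u|$ is omitted if $d=1$. If $k\geq1$ and $L:=\log\dfrac{4\gamma}{\nu b^2\log(1/b)}$, then
\begin{align}
r_j&=\frac\kappa b+\frac1\lambda\Big[\Big(j-\frac{k+1}2\Big)L+\log\frac{\Gamma(k-j+1)}{\Gamma(j)}\Big]+o(1),\label{pos}\\
s&=(1+o(1))\,\frac{\chi\lambda^2\gamma}{k\,\Gamma(k)^2}\,\frac{e^{(k-1)L}}b\,e^{-\theta/b}.\label{law}
\end{align}
\end{theo}

For $d=1$, formula \eqref{law} reads
\[
s\sim\frac8{\pi k\,\Gamma(k)^2}\Big(\frac{32}{\pi b^2\log(1/b)}\Big)^{k-1}\frac{e^{-\pi/b}}b.
\]
This confirms the prediction of \cite{C1}, and for $k=1$ it is the law of \cite{BMR}. For $d\geq2$ the rings gather at the radius $\kappa/b$. Whether they can enclose a central peak depends on the dimension.

\begin{theo}[A threshold dimension]\label{T3}
In Theorem \ref{T2}, if $d\geq3$ and $u\neq0$, then $k=0$.
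\end{theo}

Thus Theorem \ref{T1}(ii) is false in every dimension $d\geq3$. A central peak emits a mass flux of order $bs$, which has to pass through the region of small amplitude that separates it from the rings. This forces $\theta\geq\pi/3$, and
\begin{equation}\label{num}
\theta|_{d=2}=1.228\ldots>\frac\pi3>0.967\ldots=\theta|_{d=3}.
\end{equation}
In terms of the index used in \cite{DF}, we obtain the following.

\begin{coro}\label{C}
Let $j\geq2$, and assume that $d\leq2$ or that $j$ is even. For all small $s>0$ there is a profile such that $|\Psi|$ has exactly $j$ intervals of monotonicity in $(0,\infty)$.
\end{coro}

Let us describe the proofs. An Emden--Fowler transformation reduces \eqref{prof}, up to a term of order $bs$, to a one-dimensional equation whose potential has a maximum near $r=\kappa/b$. The Hamiltonian of this equation is a pointwise Pohozaev function. Each bump changes it by an amount proportional to the position of the bump, and its value after a bump determines the distance to the next one. This gives \eqref{pos} by induction. After the last bump the solution must be outgoing, and comparing the outgoing flux with the total mass gives \eqref{law}. For existence we shoot from the origin with the parameters $\Psi(0)$ and $b$, and match the Pohozaev function and the flux with those of an outgoing solution.

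Several ingredients have precedents. An induction over bubbles based on a pointwise Pohozaev identity is used in \cite{GST} to find sharp constants for nodal Lane--Emden solutions. Pohozaev functions of the type used here appear in \cite{SW}. For real semiclassical problems, clusters of spikes, spherical layers and clusters of layers were constructed in \cite{KW}, \cite{AMN} and \cite{MNW}, respectively. We cross the turning point with Langer's Airy approximation \cite{O}, as is done in \cite{BMR}.

Section \ref{S2} collects identities and elementary estimates. Sections \ref{S3} and \ref{S4} treat the outgoing tail and the chain of bumps. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S5}, and Theorem \ref{T1} in Section \ref{S6}. Section \ref{S7} contains the proof of Corollary \ref{C} and two remarks.

\section{The radial equation}\label{S2}

Throughout, $s$ is small and $c,C$ are positive constants independent of $s$ and $b$. We write
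\[
a:=\frac2{p-1}=\frac d2-s,\qquad y:=br,\qquad\omega(y):=1-\frac{y^2}4,\qquad S(y):=\int_0^y\sqrt{\omega_+}.
\]
Then $\omega(\kappa)=\lambda^2$, $S(y)=\pi/2$ for $y\geq2$, and $\theta=\pi-2S(\kappa)$. Let
\[
P:=e^{ibr^2/4}\Psi,\qquad A:=|P|,\qquad U:=r^{\frac{d-1}2}P,\qquad J:=\Im(\bar UU').
\]
With $c_d:=(d-1)(d-3)/4$, equation \eqref{prof} takes the equivalent forms
\begin{equation}\label{P}
\Delta P-\omega P+A^{p-1}P=ibsP,\qquad U''=(\omega+c_dr^{-2}+ibs-A^{p-1})U,
\end{equation}
and the flux satisfies
\begin{equation}\label{flux}
J'=bs|U|^2.
\end{equation}
A solution is \emph{regular} if $P(0)>0$ and $P'(0)=0$. In that case $J(0)=0$, so $J>0$ for $r>0$ and $P$ never vanishes. For a nonvanishing solution,
\begin{equation}\label{sub}
\Delta A\geq(\omega-A^{p-1})A;\qquad\text{in particular, $A^{p-1}\geq\omega$ at every maximum.}
\end{equation}
The energy $E:=|P'|^2-\omega A^2+\frac2{p+1}A^{p+1}$ satisfies
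\begin{equation}\label{E}
E'=-\frac{2(d-1)}r|P'|^2+\frac{by}2A^2+2bs\Im(\bar PP').
\end{equation}
For $y\leq4$ this gives $E'\leq Cb(E+C)$. Hence, for regular solutions with bounded $P(0)$,
\begin{equation}\label{bd}
|P|+|P'|\leq C\quad\text{and}\quad0\leq\Im(\bar PP')\leq Cs\qquad\text{on }[0,4/b].
\end{equation}

\begin{lemma}\label{decay}
Let $y_0<2$ and $\delta\in(0,1)$. If $\eps>0$ is small, $b\leq\eps$, and $0<A\leq\eps$ on $[r',r'']\subset[0,y_0/b]$, then $r^{d-1}A'$ is strictly increasing there. If also $r'\geq1/\eps$ and $r''\geq r'+1$, then on this interval
\[
|P|+|P'|\leq CA(r')e^{-(1-\delta)(S(y)-S(br'))/b}+CA(r'')e^{-(1-\delta)(S(br'')-S(y))/b}.
\]
\end{lemma}
\begin{proof}
The first claim follows from \eqref{sub}. The functions $\phi=e^{\pm(1-\delta)S(br)/b}$ satisfy $\Delta\phi=((1-\delta)^2\omega+O(\eps))\phi\leq(\omega-A^{p-1})\phi$. The maximum principle gives the bound for $A$, and \eqref{P} on intervals of length one gives it for $P'$.
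\end{proof}

\begin{lemma}\label{growth}
Let $\delta>0$, let $f\geq0$ be a constant, and let $b$ be small in terms of $\delta$. If $|Y''-\omega Y|\leq\delta^2|Y|+f$ between $r,r'\in[0,3/b]$, then
\[
(|Y|+|Y'|)(r)\leq C_\delta\big((|Y|+|Y'|)(r')+f/b\big)\,e^{(|S(br)-S(br')|+6\delta)/b}.
\]
\end{lemma}
\begin{proof}
Let $h^2=|\omega|+\delta^2$ and $N^2=|Y'|^2+h^2|Y|^2$. Then, almost everywhere,
\[
|N'|\leq\frac{\omega_++\delta^2+|h'|}hN+f\leq(\sqrt{\omega_+}+2\delta)N+f,
\]
and Gronwall's lemma applies.
\end{proof}

The next lemma turns finiteness of the energy into a pointwise inequality. The identity in its proof is a variant of \cite[Lemma 2.1]{YRZ}.

\begin{lemma}\label{rad}
There is $\eps>0$ such that, if $\Psi$ is a profile, $r'\geq1/\eps$, and $A\leq\eps$ on $[r',\infty)$, then
\[
\mathcal E:=\Big|\Psi'+\frac ar\Psi\Big|^2-\Big(1+\frac{a(d-2-a)}{r^2}\Big)A^2+\frac2{p+1}A^{p+1}\leq0\quad\text{on }[r',\infty).
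\]
\end{lemma}
\begin{proof}
Let $\Lambda=\Psi'+\frac ar\Psi$ and $a'=a(d-2-a)$. By \eqref{prof},
$\Lambda'=(\frac{a-d+1}r-ibr)\Lambda+(1+a'r^{-2}-A^{p-1})\Psi$. Therefore
\[
(r^{2a}\mathcal E)'=r^{2a-1}\Big((2-4s)|\Lambda|^2-\frac4{p+1}A^{p+1}+\frac{2a'}{r^2}A^2\Big).
\]
Where $\mathcal E>0$ we have $|\Lambda|^2\geq\mathcal E+A^2/2$, so the right-hand side is positive and $|\Psi'|\geq|\Lambda|/2$. If $\mathcal E$ were positive at one point, $r^{2a}|\Psi'|^2$ would thus be bounded below by a positive constant from that point on. Since $2a<d$, this contradicts $\nabla\Psi\in L^2$.
\end{proof}

\section{The outgoing tail}\label{S3}

In this section $b$ is small, $s\leq b^2$, and $0<bR\leq\frac32$. If $d\geq2$ we also assume $bR\geq\frac12$. Let
\[
G(r):=e^{-(r-R)/d}+\frac{b^2}{1+y^2}.
\]
A \emph{$\delta$-tail} is a nonvanishing solution of \eqref{P} on $[R,\infty)$ such that $A^{p-1}\leq\delta G$ and $\Psi'/\Psi$ is bounded.

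\begin{prop}\label{tail}
Let $\delta$ be small and $\delta':=\delta+b^{2/3}$. Every $\delta$-tail has finite energy and satisfies $|U|'<0$. Moreover,
\begin{align}
U'/U&=-\sqrt\omega+O(\delta')\qquad\text{for }y\leq\tfrac74,\label{t1}\\
J(3/b)&=(1+O(\delta'))\sqrt{\omega(bR)}\,|U(R)|^2e^{-(\pi-2S(bR))/b}.\label{t2}
\end{align}
For every $A_0\in(0,c)$ there is a $CA_0^{p-1}$-tail with $P(R)=A_0$, such that $P'(R)$ depends continuously on $(A_0,b,R)$.
\end{prop}

We start with an approximate solution. Let $h:=|\omega|^{1/2}+b^{1/3}$.

\begin{lemma}\label{airy}
There is a nonvanishing function $V$ on $[0,\infty)$ with
\[
V''=\big(\omega+ibs+b^2\varphi(y)+O(bs/(1+y^2))\big)V,
\]
where $\varphi$ is a fixed smooth function with $\varphi=O(y^{-2})$ and $\varphi'=O(y^{-3})$ at infinity. The function $Z:=V'/V$ satisfies
\begin{equation}\label{Z}
|Z|\geq ch,\qquad|Z'|\leq Cb(1+y)/h,\qquad\Re Z\leq-cb/(1+y).
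\end{equation}
Furthermore,
\begin{align}
Z&=-\sqrt\omega+O(b),&|V|^2&=(1+O(b))\,\omega^{-1/2}e^{(\pi-2S(y))/b}&&\text{for }y\leq\tfrac74,\label{V1}\\
Z&=i\sqrt{-\omega}+O(b/y),&|V|^2&=(1+O(b))\,|\omega|^{-1/2}(1+y^2)^s&&\text{for }y\geq3.\label{V2}
\end{align}
\end{lemma}
\begin{proof}
Let $\zeta(y)$ be the smooth solution of $\zeta\zeta'^2=\omega$ with $\zeta(2)=0$ and $\zeta'<0$. Then $\frac23\zeta^{3/2}=\frac\pi2-S$ for $y\leq2$, and $|\zeta'|\asymp(1+y)^{1/3}$. Put $z=b^{-2/3}\zeta(br)$, $\mathcal A=\mathrm{Bi}+i\mathrm{Ai}$, and
\[
V_0:=\sqrt\pi\,b^{-1/6}|\zeta'|^{-1/2}\mathcal A(z),\qquad V:=(1+y^2)^{s/2}V_0.
\]
Then $V_0''=(\omega+b^2\varphi)V_0$ with $\varphi=|\zeta'|^{1/2}(|\zeta'|^{-1/2})''$, and
\[
Z_0:=\frac{V_0'}{V_0}=b^{1/3}\zeta'\,\frac{\mathcal A'}{\mathcal A}(z)-\frac{b\zeta''}{2\zeta'}.
\]
We use the following facts \cite[\S\S9.7, 9.8, 9.11]{DLMF}. On $\R$ one has $|\mathcal A|>0$ and $|\mathcal A|'>0$, and
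\begin{align*}
\mathcal A'/\mathcal A&=z^{1/2}+O(z^{-1}),&\pi|\mathcal A|^2&=z^{-1/2}e^{\frac43z^{3/2}}(1+O(z^{-3/2}))&&(z\to+\infty),\\
\mathcal A'/\mathcal A&=-i|z|^{1/2}+\tfrac1{4|z|}+O(|z|^{-5/2}),&\pi|\mathcal A|^2&=|z|^{-1/2}(1+O(|z|^{-3/2}))&&(z\to-\infty).
\end{align*}
These give \eqref{V1} and \eqref{V2} for $V_0$, with $s=0$. They also give $|\mathcal A'/\mathcal A|\asymp(1+|z|)^{1/2}$ and $(\mathcal A'/\mathcal A)'=z-(\mathcal A'/\mathcal A)^2=O((1+|z|)^{-1/2})$. Since $h\asymp b^{1/3}|\zeta'|(1+|z|)^{1/2}$, the first two bounds in \eqref{Z} hold for $Z_0$.

For the third bound, note that $\Re(\mathcal A'/\mathcal A)\geq c/(1+|z|)$. Hence $\Re Z_0\leq-cb/(b^{2/3}+|\zeta|)+Cb\leq-b$ in a small fixed neighborhood of $y=2$. To the left of it, $\Re Z_0=-\sqrt\omega+O(b)$. To the right of it, $\Re Z_0=-\frac{by}{2(y^2-4)}+O(b^2y^{-3})$.

Finally, $Z=Z_0+bsy/(1+y^2)$, and the added term does not affect these estimates. The equation for $V$ follows from $V''/V=Z'+Z^2$, because $2Z_0=iy+O(1/y)$ for $y\geq3$.
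\end{proof}

\begin{lemma}\label{volt}
If $g$ is continuous and $|g|\leq\delta G$, then $U''=(\omega+c_dr^{-2}+ibs-g)U$ has a solution $Vw_g$ on $[R,\infty)$ with
\[
|w_g-1|+|w_g'|\leq C\delta',\qquad|w_g'|\leq C\delta'b/y\ \text{ for }y\geq\tfrac74,\qquad
\|w_g-w_{\tilde g}\|_\infty\leq C\|(g-\tilde g)/G\|_\infty.
\]
\end{lemma}
\begin{proof}
The equation is $(V^2w')'=FV^2w$, where $F=b^2\varphi_1(y)-g+O(b^3/(1+y^2))$ and $\varphi_1=c_dy^{-2}-\varphi$. Recall that $c_1=0$. We solve
\begin{equation}\label{vol}
w(r)=1+\int_r^\infty K(r,\tau)F(\tau)w(\tau)\,d\tau,\qquad K(r,\tau):=V(\tau)^2\int_r^\tau V^{-2}.
\end{equation}
By \eqref{Z}, $|V|$ is decreasing. Writing $V^{-2}=-(V^{-2})'/(2Z)$ and integrating by parts, we get
\[
|K(r,\tau)|\leq\sup_{[r,\tau]}|Z|^{-1}+C\int_{br}^{b\tau}(1+y)h^{-3}\,dy.
\]
This is at most $C$ if $b\tau\leq\frac74$, and at most $Cb^{-1/3}$ in general. Since $G\leq Cb^2y^{-2}$ for $y\geq\frac74$, it follows that $\int|K|G\leq C$ and $\int|KF|\leq C\delta'$. So \eqref{vol} has a unique bounded solution, it satisfies $|w-1|\leq C\delta'$, and it depends on $g$ as claimed.

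Next, $w'=-V^{-2}\int_r^\infty FV^2w$, which gives $|w'|\leq C\delta'$. Let $y\geq\frac74$. There $Fw=b^2\varphi_1+O(\delta'b^2y^{-2})$, and the error term contributes $O(\delta'b/y)$ to $w'$. In the main term we write $V^2=(V^2)'/(2Z)$ and obtain
\[
\Big|V^{-2}\int_r^\infty b^2\varphi_1V^2\Big|\leq\frac{Cb^2}{y^2h}+Cb^2\int_{br}^\infty\Big(\frac1{y^3h}+\frac1{yh^3}\Big)dy\leq\frac{Cb^{5/3}}{y^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{tail}]
The function $\Psi_g:=e^{-ibr^2/4}r^{-(d-1)/2}Vw_g$ satisfies $|\Psi_g|\asymp r^{-a}$ and $\Psi_g'/\Psi_g=O(1/r)$ as $r\to\infty$, with constants depending on $b$. In particular it has finite energy.

Given a $\delta$-tail, take $g=A^{p-1}$. The Wronskian of $U$ and $Vw_g$ is constant, and it equals $UVw_g(\Psi_g'/\Psi_g-\Psi'/\Psi)=O(r^{2s-1})$. Hence $U$ is a multiple of $Vw_g$. Lemmas \ref{airy} and \ref{volt} now give $|U|'<0$, \eqref{t1}, and $J(3/b)=(1+O(\delta'))|U(R)/V(R)|^2$, which is \eqref{t2}.

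For the existence part let
\[
P_g(r):=A_0\Big(\frac Rr\Big)^{\frac{d-1}2}\frac{V(r)w_g(r)}{V(R)w_g(R)}.
\]
By Lemma \ref{airy}, $|P_g|\leq CA_0e^{-0.4(r-R)}$ for $y\leq\frac74$, and $|P_g|\leq CA_0e^{-c/b}y^{-a}$ for $y\geq\frac74$. Thus $|P_g|^{p-1}\leq CA_0^{p-1}G$. By Lemma \ref{volt}, the map $g\mapsto|P_g|^{p-1}$ has Lipschitz constant at most $CA_0^{p-1}$ in the norm $\|g/G\|_\infty$. It is therefore a contraction of a small fixed ball, and its fixed point gives the tail. Along a convergent sequence of parameters the functions $w_g$ are bounded in $C^1$, and we may pass to the limit in \eqref{vol} and in the formula for $w'$ by dominated convergence. Continuity follows from the uniqueness of the fixed point.
\end{proof}

\section{Chains of bumps}\label{S4}

For $d\geq2$ let
\[
\alpha:=\frac{2(d-1)}{p+3},\qquad\beta:=\frac{(p-1)\alpha}2,\qquad\lambda_s:=\frac1{\sqrt{1+\beta}},\qquad r_*:=\frac{2\lambda_s\sqrt\beta}b,\qquad x:=\frac r{r_*}.
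\]
Then $\lambda_s=\lambda+O(s)$ and $br_*=\kappa+O(s)$. Define $t$ and $v$ by
\[
t=\lambda_s\int_{r_*}^rx^{-\beta}\,dr,\qquad P(r)=\lambda_s^ax^{-\alpha}v(t).
\]
For $d=1$ let $t=r\in\R$, $v=P$, $\lambda_s=1$ and $r_*=0$, and read all powers of $x$ as $1$. Since $2\alpha+\beta=d-1$, equation \eqref{P} becomes
\begin{equation}\label{v}
\ddot v-Wv+|v|^{p-1}v=ibs\lambda_s^{-2}x^{2\beta}v,\qquad W:=\lambda_s^{-2}x^{2\beta}\Big(\omega+\frac{\alpha(d-2-\alpha)}{r^2}\Big),
\end{equation}
with $W=\omega$ if $d=1$. Set
\[
H:=|\dot v|^2-W|v|^2+\frac2{p+1}|v|^{p+1},\qquad I:=\Im(\bar v\dot v)=\lambda_s^{-2a-1}x^{d-1}\Im(\bar PP').
\]
We have the pointwise Pohozaev identity
\begin{equation}\label{poho}
\dot H=-\dot W|v|^2+2bs\lambda_s^{-2}x^{2\beta}I,\qquad-\frac{dW}{dr}=\frac{x^{2\beta}}{2\lambda_s^4r}\big(b^2(r^2-r_*^2)+O(r^{-2})\big),
\end{equation}
where the error term is absent if $d=1$.

For the rest of the section $b\to0$, $s\leq b^3$, and $P$ is regular with bounded $P(0)$. Let $\ell:=\log(1/b)$. All statements refer to a range $t=O(\ell)$, with any fixed implied constant. In such a range
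\begin{equation}\label{W}
W=1+O(b^2\ell^2),\qquad-\dot W=\nu b^2t+O(b^3\ell^2),\qquad I=O(b^3),\qquad r=\frac\kappa b+\frac t\lambda+o(1).
\end{equation}
We assume that
\begin{equation}\label{Hs}
H=O(b^2\ell^2)\quad\text{at some point }t=O(\ell).
\end{equation}
By \eqref{poho} and \eqref{W}, the same bound then holds throughout the range. Let $m:=\int_\R q^2$ and $q_\infty:=\lim_{t\to\infty}e^tq(t)$. A beta integral gives $q_\infty^2/m=\gamma$.

We fix a small $\sigma=\sigma(d)>0$, put $\eta:=b^\sigma$, and call a component of $\{|v|\geq\eta\}$ a \emph{bump}.

\begin{prop}\label{chain}
\begin{enumerate}
\item[(i)] A bump is an interval $[t_*^-,t_*^+]$ containing exactly one critical point $t_*$ of $|v|$, its center. On it $|v|=q(\cdot-t_*)+O(b)$, and
\[
t_*^\pm=t_*\pm\log(q_\infty/\eta)+o(1),\qquad H(t_*^+)-H(t_*^-)=\nu mb^2(t_*+o(1)).
\]
The bump contains exactly one maximum of $A$, located at $t_*+o(1)$. Outside the bumps, $A$ has no maxima and $H$ varies by $O(b^2\eta)$.
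\item[(ii)] If $H(t_*^+)=-h\leq-b^2$, then there is a next bump, with center $t_*+\log(4q_\infty^2/h)+o(1)$.
\item[(iii)] If $t_0$ is a critical point of $|v|$ outside the bumps and $H(t_0)=-h\leq-b^2$, then there is a next bump, with center $t_0+\frac12\log(4q_\infty^2/h)+o(1)$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $|v(\tau)|\geq\eta$, and rotate the phase so that $v(\tau)>0$. Then $\Im\dot v(\tau)=O(b^3/\eta)$, and the function $\Phi(X,Y)=Y^2-X^2+\frac d{d+2}X^{2+4/d}$ is $O(b^2\ell^2)$ at $(v,\Re\dot v)(\tau)$. Where $X\geq\eta/2$ and $|\Phi|$ is small, we have $|\nabla\Phi|\geq c\eta$. Hence $(v,\dot v)(\tau)$ lies within $O(b^2\ell^2/\eta)$ of a point $(q,\dot q)(\tau-t')$, with $|\tau-t'|\leq\sigma\ell+C$. By Gronwall's lemma, if $\sigma$ is small,
\[
\|v-q(\cdot-t')\|_{C^2(|t-t'|\leq2\sigma\ell)}\leq Cb^{2-C\sigma}\ell^2\leq b.
\]
On this interval $q\geq c\eta^2\gg b$, so $|v|=q(\cdot-t')+O(b)$ in $C^1$. The same holds in $C^2$ at bounded distance from $t'$. This proves the claims on $|v|$ and $t_*^\pm$, with $t_*=t'+O(b)$. Together with \eqref{sub}, it also proves the claims on the maxima of $A$. By \eqref{poho} and \eqref{W}, the increment of $H$ is
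\[
\int_{t_*^-}^{t_*^+}\nu b^2t\,q(t-t_*)^2\,dt+O(b^3\ell^3)=\nu mb^2t_*+o(b^2).
\]
Outside the bumps, $|\dot H|\leq Cb^2\ell\eta^2$.

(ii), (iii) Let $N=|v|^2$. As long as $N\leq\eta^2$, we have $H=-h(1+O(\eta))$ and
\[
\ddot N=2H+4WN+O(\eta^{p-1}N).
\]
The definition of $H$ gives $WN\geq-H$. Hence $M:=N-h/2$ satisfies
\[
M\geq N/3\geq b^2/4,\qquad\ddot M=4(1+O(b^c))M.
\]
In case (ii), comparison with $\cosh(1.9\,t)$ shows that $M$ cannot decrease on an interval longer than $2\ell$. So it reaches a critical point $t_0$.

In both cases $|\dot v|^2=I^2/N=O(b^4)$ at $t_0$, and therefore $N(t_0)=h(1+o(1))$. Since $b^c\ell\to0$, comparison gives $M=(1+o(1))\frac h2\cosh(2(t-t_0))$. Thus $N$ reaches $\eta^2$ on either side of $t_0$ at distance $\frac12\log(4\eta^2/h)+o(1)$. Now apply (i).
\end{proof}

\section{Profiles with boundedly many maxima}\label{S5}

Here we prove Theorems \ref{T2} and \ref{T3}. We fix a sequence of profiles with $s\to0$ and a bounded number of maxima, and pass to subsequences without further notice.

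\begin{lemma}\label{L1}
We have $b\to0$, and $\Psi(0)$ is bounded. If $\Psi(0)\to\mu\neq1$, then $P$ and $\Psi$ converge in $C^2_{loc}$ to zero or to a bound state.
\end{lemma}
\begin{proof}
Let $\varrho=\max\{1,b^{1/2},\Psi(0)^{1/a}\}$. The functions $P(\cdot/\varrho)/P(0)$ converge locally to the real solution of
\[
\Delta X+(e_1r^2/4-e_2)X+e_3|X|^{4/d}X=0,\qquad X(0)=1,
\]
where $e_i\geq0$ and $\max e_i=1$. If $e_1>0$, then $X$ has infinitely many zeros by Sturm comparison. The same holds if $e_1=e_2=0$, since $X$ then solves a Sobolev subcritical Lane--Emden equation. Both cases contradict the bound on the number of maxima. So $e_1=0<e_2$, which is the first claim.

It follows that $P$ and $\Psi$ converge to the solution $u$ of \eqref{bs} with $u(0)=\mu$. If $\mu\neq1$ and $u$ does not decay, then $u$ is periodic and nonconstant (for $d=1$) or oscillates around $\pm1$ (for $d\geq2$). This is excluded for the same reason.
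\end{proof}

From now on $\mu\neq1$, and $u$ and $r_j$ are as in Theorem \ref{T2}. Let $y_j:=\lim b|r_j|\in[0,\infty]$.

\begin{lemma}\label{L2}
If $\liminf br'\geq2$, then $A(r')\to0$. Moreover, $|\Psi'|\leq\frac54A$ and $A\leq C\sqrt s\,y^{-a}$ for $y\geq3$.
\end{lemma}
\begin{proof}
Suppose that $A(r')\geq\eps$. If $br'>4$, replace $r'$ by the first point of $[4/b,\infty)$ at which $A\geq\eps$. By \eqref{bd}, $A\leq C$ on $[0,r']$. Let $X(\tau)=P(r'+\tau/(br'))$. This function is bounded on $[-1,0]$ and solves an equation with locally bounded coefficients, so $X'(0)$ is bounded. By \eqref{flux}, $\Im(\bar XX')(0)=O(s)$. Up to a phase, $X$ therefore converges locally to a nonzero real solution of
\[
X''+(\tfrac14-e_0)X+e_0|X|^{4/d}X=0,\qquad e_0=\lim(br')^{-2}\in[0,\tfrac14].
\]
Such a solution has infinitely many zeros, a contradiction.

Lemma \ref{rad} now applies on $[3/b,\infty)$ and gives $|\Psi'|\leq\frac54A$. Since $\Im(\bar PP')=\frac y2A^2+\Im(\bar\Psi\Psi')$, we get $J\geq\frac{2y-5}4|U|^2$. By \eqref{flux} and \eqref{bd}, $J\leq J(3/b)(2y-5)^{2s}\leq Csb^{1-d}y^{2s}$. The bound on $A$ follows.
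\end{proof}

\begin{lemma}\label{L3}
For every $y_0\in(\frac32,2)$,
\begin{equation}\label{exp}
|P|+|P'|\leq Ce^{-c\operatorname{dist}(r,\{0,r_1,\dots,r_k,y_0/b\})}\quad\text{on }[0,y_0/b].
\end{equation}
Moreover, for each $j$, either $y_j=\kappa$ or $y_j\geq2$.
\end{lemma}
\begin{proof}
Take $\eps$ from Lemma \ref{decay} with $\delta=\frac12$. There is $D>0$ such that, far enough along the sequence, every $r\in[D,y_0/b]$ with $|E(r)|\leq1/D$ and $A(r)\geq\eps$ lies within distance $D$ of a maximum. Indeed, otherwise we let $D\to\infty$ and use \eqref{bd}. Translates of $P$ then converge to a nonzero solution of $X''-\omega(y)X+|X|^{4/d}X=0$, for a fixed $y\leq y_0$, with zero energy and zero flux. This is a soliton, so $A$ has a maximum at bounded distance, a contradiction.

Fix a large $r'$. Since $u$ decays, eventually $|E(r')|\leq1/(4D)$. Let $[r',r'']\subset[r',y_0/b]$ be the maximal interval on which $|E|\leq1/D$. By Lemma \ref{decay}, $|P|+|P'|$ decays there exponentially with the distance to $\{r',r'',r_1,\dots,r_k\}$, with constants independent of $r'$. Then \eqref{E} shows that $E$ varies by at most $C(1/r'+b)<1/(2D)$. So $r''=y_0/b$, and \eqref{exp} follows.

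Suppose now that $\kappa\neq y_j<2$, with $r_j>0$. Then $r_j\to\infty$. Choose $y_0>y_j$ and a small $\delta$ such that $[(1-\delta)y_j,(1+\delta)y_j]\subset[0,y_0)\setminus\{\kappa\}$ and no ratio $r_i/r_j$ tends to $1\pm\delta$. By \eqref{flux} and \eqref{exp}, $\Im(\bar PP')\leq Cbs$. Thus, on $[(1-\delta)r_j,(1+\delta)r_j]$, identity \eqref{poho} reads
\[
\frac{dH}{dr}=\frac{x^{2\alpha+2\beta}}{2\lambda_s^{2a+4}r}\Big((y^2-\kappa^2+o(1))A^2+O(b^2s^2r)\Big).
\]
The coefficient of $A^2$ stays away from zero, and $A\geq c$ near $r_j$ by \eqref{sub} and \eqref{bd}. The term $O(b^2s^2r)$ has integral $O(s^2)$. So $H$ changes by at least $c\,x(r_j)^{2\alpha+2\beta}/r_j$ across the interval. But \eqref{exp} gives $|H|\leq Cx(r_j)^{2\alpha+2\beta}e^{-cr_j}$ at both endpoints, a contradiction.
\end{proof}

\begin{lemma}\label{L4}
We have $s\leq e^{-c/b}$, and $A\leq e^{-c/b}y^{-a}$ for $y\geq\frac32$. Every $y_j$ equals $\kappa$, and $k\geq1$ if $u=0$.
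\end{lemma}
\begin{proof}
Suppose first that $u=0$ and no $y_j$ equals $\kappa$. By Lemmas \ref{L2} and \ref{L3}, $A\to0$ uniformly, so $\mathcal E\leq0$ outside a fixed ball. On the other hand, $\Psi/\Psi(0)$ converges locally to the regular solution of $\Delta\phi=\phi$, for which $\phi'/\phi=1-\frac{d-1}{2r}+O(r^{-2})$. Hence the limit of $\mathcal E/A^2$ is $\frac1r+O(r^{-2})$. This is positive for large $r$, a contradiction.

Thus $u\neq0$ or some $y_j$ equals $\kappa$. Since $\kappa<\frac32$, \eqref{flux} and \eqref{exp} give $cbs\leq J(\frac3{2b})\leq e^{-c/b}$. This proves the bound on $s$.

By Lemma \ref{L2}, the bound on $A$ holds for $y\geq3$, and $|U|+|U'|\leq e^{-c/b}$ at $y=3$. Since $A\to0$ uniformly for $\frac32\leq y\leq3$, Lemma \ref{growth} applies to $U$ there with any $\delta>0$. It extends the bound to $y\geq y'$, for some $y'<2$ close to $2$. For $\frac32\leq y\leq y'$ we use \eqref{exp} with $y_0>y'$.

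Hence $P$ is an $o(1)$-tail on $[\frac3{2b},\infty)$. By Proposition \ref{tail} it has no maxima there, so every $y_j$ equals $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If $k=0$, the preceding lemmas give the result. Let $k\geq1$, and let $t_j$ correspond to $r_j$.

\emph{Localization.} In the region $|y-\kappa|\leq\frac1{20}$, \eqref{poho} gives $-t\dot W\geq cb^2t^2$ for $|t|\geq1$. The term containing $I$ is exponentially small there, and so is $H$ at the two ends of the region. Suppose that $t_1\leq-K\ell$. Then $H\leq-cb^2$ on $[t_1+1,-1]$. This interval contains a point at distance at least $K\ell/(4k+4)$ from $0$ and from every $t_j$. For large $K$, \eqref{exp} gives $H=O(b^3)$ at that point, a contradiction. The same argument from the right bounds $t_k$ above. So $t_j=O(\ell)$ for all $j$. After enlarging $K$, we have $H=O(b^3)$ and $|v|<\eta$ at $t=\pm K\ell$.

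\emph{Positions.} Proposition \ref{chain} now applies. There are exactly $k$ bumps in $[-K\ell,K\ell]$, with centers $t_j+o(1)$. Together with \eqref{exp} and Lemma \ref{L4}, this gives \eqref{shape}. Adding the increments of $H$, we find
\[
H(t_j^+)=\nu mb^2(t_1+\dots+t_j+o(1)),\qquad t_1+\dots+t_k=o(1).
\]
Consecutive centers are at least $\sigma\ell$ apart, so $t_1+\dots+t_j\leq-c\ell$ for $j<k$. Thus $-H(t_j^+)\asymp b^2\ell$, and Proposition \ref{chain}(ii) gives $t_{j+1}-t_j=(2+o(1))\ell$. Therefore
\[
t_j=(2j-k-1+o(1))\ell,\qquad-H(t_j^+)=(1+o(1))\nu mb^2\ell\,j(k-j)\quad(j<k).
\]
A second use of Proposition \ref{chain}(ii) gives $t_{j+1}-t_j=L-\log(j(k-j))+o(1)$. Since the $t_j$ sum to $o(1)$,
\begin{equation}\label{tj}
t_j=\Big(j-\frac{k+1}2\Big)L+\log\frac{\Gamma(k-j+1)}{\Gamma(j)}+o(1).
\end{equation}
By \eqref{W}, this is \eqref{pos}.

\emph{Flux balance.} Let $R$ correspond to $t_k^+$. There are no maxima beyond $R$, so $A=o(1)$ on $[R,\frac7{4b}]$. Lemmas \ref{decay} and \ref{L4} give $A\leq C\eta e^{-0.4(r-R)}+e^{-c/b}$ on this interval. Hence $P$ is an $o(1)$-tail on $[R,\infty)$. Reading $r_*^{d-1}$ as $1$ if $d=1$, we have
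\[
|U(R)|^2=(1+o(1))r_*^{d-1}\lambda^d\eta^2,\qquad\frac{S(bR)-S(\kappa)}b=t_k+\log\frac{q_\infty}\eta+o(1).
\]
So \eqref{t2} gives
\[
J(3/b)=(1+o(1))\,r_*^{d-1}\lambda^{d+1}q_\infty^2e^{2t_k}e^{-\theta/b}.
\]
On the other hand, \eqref{flux}, \eqref{shape}, \eqref{exp} and Lemma \ref{L4} give
\[
J(3/b)=bs\int_0^{3/b}|U|^2=(1+o(1))\,bs\,r_*^{d-1}\lambda^{d-1}\frac{km}\chi.
\]
Here, for $d\geq2$, the contribution of $u$ to the integral is $O(1)=o(r_*^{d-1})$. Comparing the two expressions and using \eqref{tj}, we obtain \eqref{law}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $d\geq2$, $u\neq0$ and $k\geq1$. Given $\delta>0$, \eqref{exp} shows that Lemma \ref{decay} applies on $[D,r_1-D]$ for a fixed large $D$. At the point where $S(y)=S(\kappa)/2$ we obtain
\[
cbs\leq J\leq r^{d-1}|P||P'|\leq e^{-((1-\delta)S(\kappa)+o(1))/b}.
\]
The first inequality holds because $u\neq0$. By \eqref{law}, $\theta\geq S(\kappa)=(\pi-\theta)/2$, that is, $\theta\geq\pi/3$. Since $\theta$ decreases with $d$, \eqref{num} forces $d=2$.
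\end{proof}

\section{Construction of the profiles}\label{S6}

Let $b_s:=\theta/\log(1/s)$ and $B:=[0.9\,b_s,\,1.1\,b_s]$. For $b\in B$,
\begin{equation}\label{sb}
e^{-1.1\theta/b}\leq s\leq e^{-0.9\theta/b},
\end{equation}
and each equality is attained at one endpoint of $B$. We consider regular solutions parametrized by a compact rectangle $\mathcal R$ whose second coordinate is $b\in B$. The value $P(0)>0$ is a continuous function on $\mathcal R$, bounded as $s\to0$. The two sides on which $b$ varies are called vertical.

\begin{prop}\label{match}
Let $\xi:\mathcal R\to\R$ be continuous, with $\xi<-\frac12$ on one vertical side and $\xi>\frac12$ on the other. Assume that, uniformly on $\mathcal K:=\{|\xi|\leq\frac12\}$, \eqref{Hs} holds and $v$ has a bump whose right endpoint $T=O(\ell)$ satisfies
\begin{equation}\label{HT}
H(T)=c_0b^2\ell\,(\xi+o(1))
\end{equation}
for a constant $c_0>0$. Assume also that $T$ is continuous on $\mathcal K$, and positive if $d=1$. Then, for small $s$, some point of $\mathcal K$ gives a profile with no maxima beyond $T$.
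\end{prop}
\begin{proof}
Let $R$ correspond to $T$, and let $\tilde P$ be the tail of Proposition \ref{tail} with $\tilde P(R)=A(R)$. We mark the quantities attached to $\tilde P$ with a tilde, and define continuous functions on $\mathcal K$ by
\[
F_1:=H(T)-\tilde H(T),\qquad F_2:=\tilde J(R)-J(R).
\]
By \eqref{t1}, $|\tilde v|+|\dot{\tilde v}|\leq C\eta e^{-(t-T)/2}$ on $[T,T+4\ell]$. Integrating \eqref{poho} over this interval gives $\tilde H(T)=o(b^2)$. So $F_1$ has the sign of $\xi$ where $|\xi|=\frac12$. By \eqref{flux} and \eqref{t2},
\[
F_2=\tilde J(3/b)-bs\Big(\int_0^R|U|^2+\int_R^{3/b}|\tilde U|^2\Big)=e^{-(\theta+o(1))/b}-se^{o(1)/b},
\]
since the sum of the integrals lies between $c$ and $Cb^{-d}$. By \eqref{sb}, $F_2<0$ if $b=0.9\,b_s$ and $F_2>0$ if $b=1.1\,b_s$.

By Tietze's theorem, we extend $F_1$ to $\mathcal R$ so that it has the sign of $\xi$ outside $\mathcal K$. We extend $F_2$ so that it keeps its sign on each horizontal side. The Poincar\'e--Miranda theorem gives a common zero, which must lie in $\mathcal K$.

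At this point $v$ and $\tilde v$ have the same values of $|v|$, $I$ and $H$ at $T$. These values determine $(\frac d{dt}|v|)^2$, and both moduli are decreasing at $T$. So the Cauchy data agree up to a phase, and $P$ coincides on $[R,\infty)$ with a rotation of $\tilde P$.
\end{proof}

For $d\geq2$, the function $\xi$ will measure the position of the first ring. Fix $\bar y\in(\kappa,\frac32)$, a small $\eps>0$ for which Lemma \ref{decay} holds with $y_0=\bar y$ and $\delta=\frac12$, and $r_0\geq0$. Suppose that $A(r_0)<\eps$ on $\mathcal R$. Let $\rho$ be the first point of $[r_0,\bar y/b]$ at which $A=\eps$, or $\rho=\bar y/b$ if there is none. Set
\begin{equation}\label{xi}
\xi:=k-1+t(\rho)/\ell.
\end{equation}
As $s\to0$, $\xi\to-\infty$ if $\rho$ stays bounded, and $\xi\to+\infty$ if $\rho=\bar y/b$.

\begin{lemma}\label{ind}
The function $\xi$ is continuous. On $\{|\xi|\leq\frac12\}$, \eqref{Hs} holds and there is a continuous $T$ as in \eqref{HT} such that $A$ has exactly $k$ maxima between $r_0$ and $r(T)$.
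\end{lemma}
\begin{proof}
Since $r^{d-1}A'$ is strictly increasing on $[r_0,\rho]$, there are no maxima in this interval, and $A'(\rho)>0$ whenever $A(\rho)=\eps$. Hence $\rho$ is continuous.

Let $|\xi|\leq\frac12$. By Lemma \ref{decay}, $|v|+|\dot v|=O(b^2)$ at $t(\rho)-K\ell$ for large $K$. So $H=O(b^4)$ there, and \eqref{Hs} holds. Since $A$ exceeds $\eps$ in every bump, the first bump after this point is the one containing $t(\rho)$. Its center is $t_1=t(\rho)+O(1)$. We claim that there are consecutive bumps with
\[
t_j=(2j-k-1+\xi+o(1))\ell,\qquad H(t_j^+)=\nu mb^2\ell\,j\,(j-k+\xi+o(1)),\qquad j=1,\dots,k.
\]
The first formula holds for $j=1$. If it holds up to $j$, then Proposition \ref{chain}(i) gives the second for $j$. If $j<k$, then $j-k+\xi\leq-\frac12$, and Proposition \ref{chain}(ii) gives the first formula for $j+1$. This proves the claim.

Take $T=t_k^+$. It is continuous because all crossings of the level $\eta$ are transversal.
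\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
Let $d\geq2$. Take $r_0=0$ and $\mathcal R=[\mu_0,\eps/2]\times B$, where the first coordinate is $P(0)$. By continuous dependence, we can choose $\mu_0=\mu_0(s)>0$ so small that $\rho=\bar y/b$ on the left side. On the right side $\rho$ is bounded, by \eqref{sub}. Lemma \ref{ind} and Proposition \ref{match} give a profile with exactly $k$ maxima. It satisfies $\Psi(0)=O(b^2)$, because $A$ is increasing on $[0,\rho]$ and is $O(b^2)$ at a point of this interval.

Let $d=1$ and $\mathcal R=[-\frac34,\frac34]\times B$, with first coordinate $\xi$. Define $\mu=P(0)>0$ by
\[
H(0)=-\mu^2+\frac2{p+1}\mu^{p+1}=\nu mb^2\ell\,\big(\xi-\lfloor k^2/4\rfloor\big),
\]
taking the root near $q(0)$ if $k$ is odd and the root near $0$ if $k$ is even. For odd $k$ there is a bump centered at $0$, on which $H$ varies by $O(b^2)$. We give it the index $\frac{k+1}2$. For even $k$, Proposition \ref{chain}(iii) gives a first bump centered at $(1+o(1))\ell$. We give it the index $\frac k2+1$. Induction as in Lemma \ref{ind} yields consecutive bumps with
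\[
t_j=(2j-k-1+o(1))\ell,\qquad H(t_j^+)=\nu mb^2\ell\,(\xi-j(k-j)+o(1)),\qquad\tfrac k2<j\leq k.
\]
Proposition \ref{match} applies with $T=t_k^+$. The resulting even profile has exactly $k$ maxima.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
Here $d=2$, $\kappa=1$, and $S(1)=0.956\ldots<0.9\,\theta$. Fix $\bar y\in(1,\frac32)$ and $\delta>0$ with $S(\bar y)+6\delta<0.9\,\theta$, and take $\eps$ small in terms of $\delta$.

\emph{Choice of the bound state.} Let $u_\mu$ be the radial solution of \eqref{bs} with $u_\mu(0)=\mu>0$, and let $\mathcal N(\mu)$ be its number of zeros. We use the following facts from the shooting method \cite{MTW}. The function $\mathcal N$ vanishes for small $\mu$ and is unbounded. It is locally constant at $\mu$ unless $u_\mu$ is a bound state. Near a bound state with $j$ zeros it takes only the values $j$ and $j+1$.

Let $\mu_*$ be the infimum of the open set $\{\mathcal N\geq n+1\}$. By these facts, $u:=u_{\mu_*}$ is a bound state with $n$ zeros. Fix a large $r_0$ such that $0<|u|<\eps/4$ and $uu'<0$ on $[r_0,\infty)$.

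For $\mu$ near $\mu_*$, we have $|u_\mu|\leq\eps$ on $[r_0,\infty)$ exactly when $(u_\mu,u_\mu')(r_0)$ lies on the local stable manifold of zero. In that case $u_\mu$ has no zeros beyond $r_0$. This manifold is an analytic curve, because the nonlinearity is cubic. Since points with $\mathcal N=n+1$ accumulate at $\mu_*$, analyticity shows that $\mu_*$ is isolated among such $\mu$. Choose $\mu_0<\mu_*<\mu_1$ close to $\mu_*$ with $\mathcal N(\mu_0)=n$ and $\mathcal N(\mu_1)=n+1$.

Both $|u_{\mu_0}|$ and $|u_{\mu_1}|$ exceed $\eps$ somewhere after $r_0$, and the two solutions first leave $(-\eps/2,\eps/2)$ through opposite endpoints. Indeed, $u_{\mu_0}$ keeps its sign after $r_0$. The function $|u_{\mu_1}|$ decreases from $r_0$ to its last zero, since a small positive minimum would have negative energy and prevent further zeros. After that zero it increases beyond $\eps$.

\emph{Separation.} Let $\mathcal R=[\mu_0,\mu_1]\times B$ and define $\xi$ by \eqref{xi}. On both vertical sides $\rho$ is bounded. We claim that every path in $\mathcal R$ joining these sides contains a point with $\rho=\bar y/b$.

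Let $X$ be the real regular solution of $\Delta X-\omega X+|X|^{p-1}X=0$ with $X(0)=P(0)$. A first exit of $X$ from $(-\eps/2,\eps/2)$ in $(r_0,\bar y/b)$ is transversal, because $\Delta X$ has the sign of $X$ at that point. So the parameters with exit through $\eps/2$ and those with exit through $-\eps/2$ form disjoint open sets. For small $s$, each of them contains one vertical side. Hence the path contains a point for which $|X|\leq\eps/2$ on $[r_0,\bar y/b]$.

For this parameter, $Y=r^{1/2}(P-X)$ satisfies $|Y|+|Y'|\leq Cs$ at $r_0$, and $|Y''-\omega Y|\leq\delta^2|Y|+s$ on $[r_0,\rho]$. By Lemma \ref{growth} and \eqref{sb},
\[
|Y|\leq Cb^{-1}e^{(S(\bar y)+6\delta-0.9\theta)/b}\to0\quad\text{on }[r_0,\rho].
\]
Thus $A(\rho)<\eps$, which proves the claim.

\emph{Conclusion.} Components of the relatively open set $\{\xi<1\}$ are path connected, so the two vertical sides lie in different components. Keep $\xi$ on one of these two components and replace it by $1$ elsewhere. The new function is continuous, and by Lemma \ref{ind} it satisfies the hypotheses of Proposition \ref{match}. We obtain one profile in each of the two components.

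Each of them has exactly $k$ maxima beyond $r_0$ and satisfies $A\leq\eps$ on $[r_0,\rho]$, where $\rho\to\infty$. Hence $\Psi(0)\to\mu_*$ and $\Psi\to u$ in $C^2_{loc}$. The energy of $u$ is nonnegative, so all its critical points are nondegenerate maxima of $|u|$, and there are $n+1$ of them. By \eqref{sub}, $A$ has exactly $n+1$ maxima in $[0,r_0]$.
\end{proof}

\section{Remarks and consequences}\label{S7}

\begin{proof}[Proof of Corollary \ref{C}]
If $d=1$, use Theorem \ref{T1}(i) with $k=j$. If $d\geq2$ and $j$ is even, use it with $k=j/2$; the origin is then a local minimum of $|\Psi|$. If $d=2$ and $j$ is odd, use Theorem \ref{T1}(ii) with $n=0$ and $k=(j-1)/2$.
\end{proof}

\begin{remark}
For a single ring in the plane, with or without a central peak, Theorem \ref{T2} gives
\[
r_1=\frac1b+o(1),\qquad s\sim\frac3{2b}\exp\Big(-\Big(\frac{2\pi}3-\frac{\sqrt3}2\Big)\frac1b\Big).
\]
This is the counterpart of the formal asymptotics in \cite{B}, where $p=3$ and $2s=d-2$.
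\end{remark}

\begin{remark}
Theorem \ref{T2} determines the asymptotics of the profiles, but we do not prove that they are unique, and we do not study their stability. The case $\Psi(0)\to1$, in which $\Psi$ converges locally to the constant solution of \eqref{bs}, is not covered.
\end{remark}

\end{document}
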